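\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}{Lemma}
\def\Z{\mathbb Z}\def\N{\mathbb N}\def\R{\mathbb R}
\def\cL{\mathcal L}\def\cA{\mathcal A}\def\cH{\mathcal H}\def\cM{\mathcal M}
\def\ux{\underline x}\def\pp{\mathsf p}

\title[Discrete heat kernel expansions in orthants]{Complete expansions of discrete heat kernels in orthants, and their logarithmic terms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the number of lattice walks between two fixed points of an orthant has a complete asymptotic expansion in powers of the length and of its logarithm, with discrete polyharmonic coefficients. This holds in every dimension and for every non-singular finite weighted step-set. In the quadrant, we show that the precise form of the expansion found by Elvey Price, Nessmann and Raschel for one family of models is valid for all step-sets, large steps included. For small steps we also decide when logarithms occur: they do so exactly when the group of the walk is infinite.
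\end{abstract}

\maketitle

\section{Introduction and main results}

\noindent Let $\mathcal S\subset\Z^d$ be a finite step-set with positive weights $\omega_s$. We assume throughout that it is \emph{non-singular}, that is, not contained in a closed linear half-space. Let $q(A,B;n)$ be the total weight of the walks of length $n$ from $A$ to $B$ that stay in the orthant $O=(0,\infty)^d$. Up to periodicity, Denisov and Wachtel \cite{DW} proved that
\begin{equation}\label{eq:DW}
q(A,B;n)\sim C\,v(A)\hat v(B)\,\mu^n n^{-\alpha},
\end{equation}
where $v$ and $\hat v$ are discrete harmonic functions, positive far from the boundary.

Much less is known about the next terms. Elvey Price, Nessmann and Raschel \cite{ENR} obtained all of them for quadrant walks that start at the corner and take the four nearest-neighbour steps and a weighted north-east step. They discovered that logarithms occur. Their proof rests on a theta function formula for the generating function, which comes from a decoupling function. Three questions arise:
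\begin{itemize}
\item Does a complete expansion exist for every step-set, in every dimension?
\item In the quadrant, does it always have the form found in \cite{ENR}?
\item Which models have logarithmic terms?
\end{itemize}
We answer the first two positively, and we settle the third for small steps in the quadrant.

\subsection{A glimpse at the main results}
The Laurent polynomial $S(x)=\sum_s\omega_sx^s$ attains its minimum $\mu$ on $O$ at a unique point $x_*$. The probabilities $p_s=\omega_sx_*^s/\mu$ have mean zero and a non-degenerate covariance matrix $(c_{ij})$. For $\emptyset\ne I\subset[d]=\{1,\dots,d\}$, put $\Delta_I=\frac12\sum_{i,j\in I}c_{ij}\partial_i\partial_j$. Let $\Pi_I$ be the set of positive degrees of the non-zero homogeneous solutions of $\Delta_I\phi=0$ in $(0,\infty)^I$ that vanish on the boundary. Equivalently, $\nu>0$ lies in $\Pi_I$ when $\nu(\nu+|I|-2)$ is a Dirichlet eigenvalue of the associated spherical simplex. The set $\Pi_I$ is discrete and contained in $[1,\infty)$, and $\Pi_{\{i\}}=\{1\}$. We omit the index when $I=[d]$.

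Let $\mathcal G$ be the additive monoid generated by all the numbers $\nu+\nu'+|I|-2$ with $I\neq\emptyset$ and $\nu,\nu'\in\Pi_I$. It contains $\N=\{0,1,\dots\}$. Set
\[
\mathcal E=\bigl\{\tfrac12(d+\nu+\nu'+g):\ \nu,\nu'\in\Pi,\ g\in\mathcal G\bigr\}.
\]

Let $\Lambda$ be the group generated by the steps, and $\Lambda_0$ the group generated by their differences. Then $q(A,B;n)=0$ unless $B-A\in\Lambda$ and $n$ lies in one residue class modulo the \emph{period} $[\Lambda:\Lambda_0]$. All expansions are understood along this class, and their coefficients are zero if $B-A\notin\Lambda$.

For a function $v$ on $O\cap\Z^d$, extended by zero, let $\triangle v(A)=\sum_s\omega_sv(A+s)-\mu v(A)$ for $A\in O$. We call $v$ \emph{polyharmonic of order} $r$ if $\triangle^rv=0$. In the variable $B$, the steps are reversed.

\begin{thm}\label{thm:orthant}
For every $d\geq1$, every non-singular step-set, all $A,B$ and every $M$,
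\[
q(A,B;n)=\mu^n\Biggl(\sum_{\alpha\in\mathcal E,\ \alpha\leq M}\ \sum_{m\geq0}v_{\alpha,m}(A,B)\frac{(\log n)^m}{n^\alpha}+o(n^{-M})\Biggr),
\]
where the sums over $m$ are finite. The function $v_{\alpha,m}$ is polyharmonic of order $\lfloor\alpha-\min\mathcal E\rfloor+1$ in each variable.
\end{thm}

Since we do not assume $\Lambda=\Z^d$, a linear change of variables extends the theorem to all rational simplicial cones. We do not treat other cones, and we do not claim that every element of $\mathcal E$ occurs. Indeed, in the plane a smaller set suffices. For $d=2$, put
\[
\theta=\arccos\bigl(-c_{12}/\sqrt{c_{11}c_{22}}\bigr),\qquad\rho=\pi/\theta>1,
\]
so that $\Pi=\{\rho,2\rho,\dots\}$.

\begin{thm}\label{thm:plane}
For every non-singular step-set in $\Z^2$, all $A,B$ and every $M$,
\[
q(A,B;n)=\mu^n\Biggl(\sum_{\substack{k\geq1,\ \ell\geq m\geq0\\ k\rho+\ell+1\leq M}}v_{k,\ell,m}(A,B)\frac{(\log n)^m}{n^{k\rho+\ell+1}}+o(n^{-M})\Biggr),
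\]
where $k$ is at most the denominator of $\rho$ if $\rho$ is rational. The function $v_{k,\ell,m}$ is polyharmonic of order $\ell-m+1$ in each variable.
\end{thm}

This contains the main theorem of \cite{ENR}. It also shows that in the quadrant a rational first exponent is never followed by an irrational one. For finite step-sets, this confirms a conjecture of Hillairet, Jenne and Raschel \cite{HJR}.

For $\mathcal S\subset\{-1,0,1\}^2$, the \emph{group of the walk} \cite{BMM,FIM} is generated by the two birational involutions that preserve $S(x,y)$ and fix $x$, respectively $y$.

\begin{thm}\label{thm:logs}
Let $\mathcal S\subset\{-1,0,1\}^2$ be non-singular, with arbitrary positive weights.
\begin{enumerate}
\item If the group is finite, then no logarithm occurs in the expansion of $q(A,B;n)$, for any $A,B$.
\item If the group is infinite, then arbitrarily high powers of $\log n$ occur, for all $A,B$ for which the expansion is not identically zero.
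\end{enumerate}
\end{thm}

By \eqref{eq:DW}, the last condition holds when $A$ and $B$ are far enough from the axes and $B-A\in\Lambda$. (In the periodic case, apply \eqref{eq:DW} to the lazy walk, which has the same resolvent up to rescaling.) Part (2) includes the infinite group models with rational $\rho$, which the first exponent does not detect.

\subsection{Earlier literature}

\subsubsection*{Complete expansions}
On the half-line, expansions are known under moment conditions \cite{DTW,Ta}. In the quadrant, Nessmann \cite{Ne} treated orbit-summable models, which gives Theorem~\ref{thm:logs}(1) in those cases. The paper \cite{ENR} treats the Kreweras model and the family above, and notes that its method applies to the other decoupled models. It also identifies the source of the logarithms that we use in Section~\ref{sec:small}: an exponent that varies with the distance to the critical point. We know of no earlier result for general step-sets in dimension $d\geq2$.

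\subsubsection*{Continuous kernels and polyharmonic functions}
The Brownian heat kernel of a cone has an expansion without logarithms \cite{CFR}; it serves in \cite{HJR} as a substitute for the discrete one. The polyharmonicity of the coefficients goes back to \cite{CFR,Ne,ENR}, and Section~\ref{sec:poly} repeats their argument.

\subsubsection*{The group of the walk}
Finiteness of the group is equivalent to D-finiteness of the full generating function; see \cite{BMM,KR,DER}. Its relation with a ratio of elliptic periods, which appears in Lemma~\ref{lem:group}, is familiar from \cite{FIM,KR,DER}.

\subsubsection*{Analytic techniques}
Section~\ref{sec:orthant} adapts to the lattice the method of matched asymptotic expansions \cite{MNP}, in Melrose's language of polyhomogeneous functions \cite{Me,Gr}. It uses Kondratiev's Mellin transform method \cite{Ko} and a compactness argument in the spirit of \cite{AL}. Section~\ref{sec:plane} uses a discrete form of Sommerfeld's integrals for wedges, and a formal computation akin to the normal form of Moser and Webster for pairs of involutions \cite{MW}.

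\subsection{Notation}
Replacing $\omega_s$ by $p_s$ divides $q(A,B;n)$ by $\mu^nx_*^{A-B}$. We therefore assume $\omega_s=p_s$ and $\mu=1$. Let $\Omega=(B+\Lambda)\cap O$. Functions on $\Omega$ are extended by zero. Put $Pu(x)=\sum_sp_su(x+s)$ for $x\in\Omega$, and $L=1-P$. The adjoint $L^*$ corresponds to the reversed steps. We study
\[
G(\epsilon)=\bigl((L+\epsilon)^{-1}\delta_B\bigr)(A)=\sum_{n\geq0}q(A,B;n)(1+\epsilon)^{-n-1}.
\]
Since $P$ is a contraction of $\ell^2(\Omega)$,
\begin{equation}\label{eq:res}
\|(L+\epsilon)^{-1}\|\leq1/\epsilon\qquad(\epsilon>0).
\end{equation}
We write $\ux=\min_ix_i$, and $|x|$ for the Euclidean norm whose Laplacian is $\Delta$. Let $\Pi_I^*=\Pi_I+|I|-2$. Let $\cH_b$ be the space of homogeneous solutions of $\Delta\phi=0$ of degree $b$ that vanish on $\partial O\setminus\{0\}$. It is finite-dimensional, and it is non-zero exactly when $b\in\Pi\cup(-\Pi^*)$. Finally, $\sigma=3/4$, and $\chi$ is a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

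\section{Walks in an orthant}\label{sec:orthant}

\noindent We solve $(L+\epsilon)u=\delta_B$ up to an arbitrarily high power of $\epsilon$, and then use \eqref{eq:res}. The solution depends on the relative sizes of $1,x_1,\dots,x_d$ and $R=\epsilon^{-1/2}$. We first introduce functions that have expansions in all these regimes.

\subsection{Functions with expansions at all scales}
Consider variables $h\in(0,c]^n$ and $y\in[1/c,\infty)^l$, and let $D_k=h_k\partial_{h_k}$. Write $u=O_*(w)$ if every derivative $D^\beta\partial_y^\gamma u$ is $O(w(1+|y|)^{-N})$ for all $N$. An \emph{exponent set} is a subset of $\R$ with finitely many elements below any given bound. A smooth function $u$ is \emph{polyhomogeneous}, with exponent sets $E_1,\dots,E_n$, if for some $C$ we have $u=O_*((h_1\cdots h_n)^{-C})$ and, for all $k$ and $M$,
\[
Q(D_k)u=O_*\bigl(h_k^M(h_1\cdots h_n)^{-C}\bigr)
\]
for some non-zero polynomial $Q$ with roots in $E_k$. We use the following standard facts \cite[Ch.~4]{Me}; see also \cite[Sec.~2.2]{Gr} and, for this form of the definition, \cite[Lem.~12]{BBG}.
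\begin{itemize}
\item As $h_k\to0$, $u$ has an expansion in \emph{terms} of the form $h_k^\alpha$ times a polynomial in $\log h_k$, with $\alpha\in E_k$. The coefficients are polyhomogeneous in the other variables, with the same exponent sets. Expansions may be differentiated, and expansions in different variables commute. One may replace $E_k$ by the set of exponents that actually occur.
\item If the exponents in $h_k$ are at least $\alpha_k$, then $u=O_*(\prod_kh_k^{\alpha_k-\eta})$ for all $\eta>0$.
\item The class is stable under products. It is also stable under changes of variables that are smooth up to the boundary and preserve each hypersurface $\{h_k=0\}$; these replace $E_k$ by $E_k+\N$.
\end{itemize}

We work in two settings, indexed by $\kappa\in\{0,1\}$. For $\kappa=0$ the variables are $x\in O$. For $\kappa=1$ they are $x\in O$ and $R>0$. Write $a\lesssim b$ for $a\leq cb$, with $c$ an arbitrary constant. Up to a permutation of the $x_i$, a \emph{chart} is one of the following regions, with the coordinates shown:
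\begin{align*}
\kappa=0:&\quad1\lesssim x_1\lesssim\dots\lesssim x_d,&&h=\bigl(\tfrac1{x_1},\tfrac{x_1}{x_2},\dots,\tfrac{x_{d-1}}{x_d}\bigr);\\
\kappa=1:&\quad1\lesssim x_1\lesssim\dots\lesssim x_k\lesssim R\lesssim x_{k+1},\dots,x_d,&&h=\bigl(\tfrac1{x_1},\tfrac{x_1}{x_2},\dots,\tfrac{x_k}R\bigr),\ y=\bigl(\tfrac{x_j}R\bigr)_{j>k}.
\end{align*}
Here $0\leq k\leq d$, and $h=1/R$ if $k=0$.

A \emph{face} is a subset $I\subset[d]$, with $I\neq[d]$ if $\kappa=0$. Given $I$, we denote by $z$ the variables other than $x_I$, including $R$ if $\kappa=1$. In a chart where the variables $x_I$ come first, the dilation $z\mapsto\lambda z$ divides one coordinate of $h$ by $\lambda$ and fixes all the others. Every coordinate of $h$ arises in this way. So a function that is polyhomogeneous in all charts has, at each face $I$, an expansion
\[
u\sim\sum_\alpha u_{I,\alpha}(x_I,z).
\]
The term $u_{I,\alpha}$ is \emph{log-homogeneous} of degree $-\alpha$ in $z$, meaning that $\lambda^\alpha u_{I,\alpha}(x_I,\lambda z)$ is a polynomial in $\log\lambda$.

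We call $u$ \emph{admissible} if it is smooth, vanishes as soon as one variable is at most $1/2$, is polyhomogeneous in all charts, and each term $u_{I,\alpha}$ has \emph{finite rank}, that is, is a finite sum of products $F(x_I)g(z)$. Define
\[
\chi_I=\prod\chi(a/b),
\]
where $a$ runs over $1$ and the $x_i$ with $i\in I$, and $b$ runs over the variables in $z$. An \emph{outer function} is a function $U$, log-homogeneous in all the variables, such that $\chi_\emptyset U$ is admissible.

\begin{lem}\label{lem:terms}
\emph{(a)} If $u$ is admissible, then $u_{I,\alpha}$ is a finite sum of products $F(x_I)g(z)$, with $F$ admissible (for $\kappa=0$) and $g$ outer of degree $-\alpha$. The exponents of $F$ at $J\subsetneq I$, increased by $\alpha$, are exponents of $u$ at $J$. The exponents of $g$ at $K\setminus I$, for $K\supsetneq I$, are exponents of $u$ at $K$.

\emph{(b)} Conversely, if $F$ is admissible and $g$ is outer of degree $-\alpha$, then $\chi_IFg$ is admissible. Its expansion at $I$ is the single term $Fg$. Its exponents at the other faces comparable with $I$ come from those of $F$ and $g$ by the rule in \emph{(a)}. It has no terms at the remaining faces.
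\end{lem}

\begin{proof}
The support of $\chi_I$ is covered by charts in which $x_I$ comes first. Their coordinates consist of chart coordinates for $x_I$, one ratio attached to $I$, and ratios of variables in $z$. The product of the first two groups is the inverse of the first variable in $z$. Each factor of $\chi_I$ has, at each face, at most one term, of exponent $0$, and this term depends on the variables of one side only. Together with the facts above, this gives (b), and the polyhomogeneity and the exponents of the functions $u_{I,\alpha}(\cdot,z)$ and $u_{I,\alpha}(x_I,\cdot)$. In a representation of $u_{I,\alpha}$ of minimal length, the factors are linear combinations of these functions.

It remains to see that their terms have finite rank. These are terms at $I$ of some $u_{J,\beta}$. If $J\subset I$, the dilations attached to $I$ do not act on $x_J$. If $J\supset I$, they dilate the variables outside $x_J$, and so preserve a finite-dimensional space containing the log-homogeneous factors of $u_{J,\beta}$. In both cases, extracting a term preserves finite rank.
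\end{proof}

An admissible function has \emph{type} $E=(E_I)$ if its exponents at each face $I$ lie in the exponent set $E_I$. We call $E$ \emph{closed} if $E_\emptyset+1\subset E_\emptyset$ and, for all faces $I\neq\emptyset$,
\[
E_I+1\subset E_I,\qquad E_\emptyset+\Pi_I\subset E_I,\qquad E_I+\Pi_I^*\subset E_\emptyset.
\]
The \emph{level} of a term $u_{I,\alpha}$ is $\alpha$ if $I\ne\emptyset$, and $\alpha+\sigma$ if $I=\emptyset$. The level of $u$ is the least level of its non-zero terms. Right-hand sides of equations are called \emph{sources}. The type and level of a source are defined in the same way, after subtracting $2$ from its exponents at $\emptyset$.

For $\kappa=0$, a function of level at least $a$ satisfies
\begin{equation}\label{eq:level}
x^\beta\partial^\beta u=O(\ux^\sigma|x|^{\eta-a})\qquad\text{for all $\beta$ and all $\eta>0$}.
\end{equation}
For sources, $\ux^\sigma$ is replaced by $\ux^{\sigma-2}$. For $\kappa=1$, a source of level at least $a$ has norm $O(R^{d-a})$ in $\ell^2(\Omega)$.

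Extend admissible functions by zero outside $O$, and set
\[
\cL u=\chi_\emptyset\cdot\Bigl(u-\sum_sp_su(\cdot+s)+\kappa R^{-2}u\Bigr).
\]
On $\Omega$, and for $R\geq1$, this equals $(L+\kappa R^{-2})u$. Let $\cL_I$ be the same operator, with $\kappa=0$, for the walk projected on the coordinates in $I$.

\begin{lem}\label{lem:L}
Let $E$ be closed. If $u$ is admissible, of type $E$ and level at least $a$, then $\cL u$ is an admissible source of type $E$ and level at least $a$. Its term of level $a$ is $\cL_Iu_{I,a}$ at $I\ne\emptyset$, and $(\kappa R^{-2}-\Delta)u_{\emptyset,a-\sigma}$ at $\emptyset$.
\end{lem}

\begin{proof}
In each chart, $(x_i+s_i)/x_i$ is smooth up to the boundary, and it is bounded below on the support of $\chi_\emptyset u(\cdot+s)$. Hence $\cL u$ is polyhomogeneous. Its expansion at $I$ is obtained by applying Taylor's formula in $z$ to the terms of $u$. Each derivative raises the exponent by $1$ and preserves finite rank. At $\emptyset$, the orders $0$ and $1$ cancel because the walk is centred.
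\end{proof}

\subsection{The continuous problem}
The following result is proved in Appendix~\ref{app}.

\begin{prop}\label{prop:cont}
Let $F$ be an outer function of degree $-\alpha-2$ whose exponents at each face $I\neq\emptyset$ lie in a set $E_I\subset[\alpha+\sigma,\infty)$. Then there is an outer function $U$ of degree $-\alpha$, with exponents in $(E_I\cup(\alpha+\Pi_I))+\N$, such that $(\kappa R^{-2}-\Delta)U=F$. Moreover, every $\phi\in\cH_{-\alpha}$ is an outer function for $\kappa=0$, with exponents in $\alpha+\Pi_I+\N$.
\end{prop}

\subsection{The discrete problem}
We prove the next two propositions together, by induction on $d$, for all walks and all cosets of $\Lambda$. The first uses the second in dimension $|I|$ for each face $I\ne\emptyset$. The second uses only the case $\kappa=0$ of the first, where $|I|<d$. So the argument is not circular.

\begin{prop}\label{prop:formal}
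Let $E$ be closed, and let $f$ be an admissible source of type $E$ and level at least $a$. For every $M$ there is an admissible $u$, of type $E$ and level at least $a$, such that $f-\cL u$ agrees on $\Omega$ with an admissible source of type $E$ and level at least $M$. If $\kappa=0$, one can choose $u$ so that $f-\cL u$ decays faster than any power on $\Omega$.
\end{prop}

\begin{prop}\label{prop:exact}
In the same situation, suppose that $\kappa=0$, $\Pi^*\subset E_\emptyset$ and $a\leq\sigma$. Then one can choose $u$ so that $\cL u=f$ on $\Omega$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:formal}]
We remove the terms of level $a$ one face at a time, in order of increasing $|I|$.

At $\emptyset$, apply Proposition~\ref{prop:cont} to the term of level $a$, with $\alpha=a-\sigma$. Since $E$ is closed and $\Pi_I\subset[1,\infty)$, the function $\chi_\emptyset U$ has type $E$ and level at least $a$. By Lemma~\ref{lem:L}, $f-\cL(\chi_\emptyset U)$ has no term of level $a$ at $\emptyset$.

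Now let $I\ne\emptyset$. Suppose that $f_{I,a}\neq0$ and that the faces $J\subsetneq I$ have been treated. Write $f_{I,a}=\sum_lF_lg_l$ as in Lemma~\ref{lem:terms}. The sources $F_l$ have type $(E_J-a)_{J\subsetneq I}$, and level at least some $\delta\in(0,\sigma]$. This family is closed, and $\Pi_I^*\subset E_\emptyset-a$ because $a\in E_I$. Proposition~\ref{prop:exact} gives functions $U_l$ of the same type and of level at least $\delta$, with $\cL_IU_l=F_l$ on the projection of $\Omega$. Add $\chi_I\sum U_lg_l$ to $u$, and replace $f$ by
\[
f-\cL\Bigl(\chi_I\sum_lU_lg_l\Bigr)-\chi_I\sum_l(F_l-\cL_IU_l)g_l.
\]
The last sum vanishes on $\Omega$. By Lemmas~\ref{lem:terms} and~\ref{lem:L}, the new source has type $E$ and level at least $a$, and it has no term of level $a$ at $I$. New terms of level $a$ can appear only at faces strictly containing $I$.

After one pass through the faces, the level has increased. The possible levels form an exponent set, so finitely many passes reach $M$.

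If $\kappa=0$, continue indefinitely. The successive corrections $u_j$ have levels tending to infinity. If $T_j\to\infty$ fast enough, the usual asymptotic sum $\sum_j(1-\chi(|x|/T_j))u_j$ is admissible, since each of its terms involves finitely many $j$. It has the required property.
\end{proof}

Let $\phi\in\cH_b$. By Proposition~\ref{prop:cont} and Lemma~\ref{lem:L}, $\chi_\emptyset\phi$ has level $\sigma-b$, while the source $\cL(\chi_\emptyset\phi)$ has level at least $1-b$. Correcting $\chi_\emptyset\phi$ by Proposition~\ref{prop:formal}, we obtain an admissible function $w_\phi$ such that
\begin{equation}\label{eq:w}
Lw_\phi\text{ decays rapidly on }\Omega,\qquad w_\phi-\chi_\emptyset\phi\text{ has level at least }1-b.
\end{equation}
It can be taken of any closed type with $-b\in E_\emptyset$. By \eqref{eq:level}, $w_\phi-\phi=O(|x|^{b-1/5})$ on $\Omega$.

The \emph{growth exponent} of a function $r$ on $\Omega$ is $\limsup_{|x|\to\infty}\log|r(x)|/\log|x|$. The next lemma is proved in Appendix~\ref{app}, using \eqref{eq:w} but not Proposition~\ref{prop:exact} in dimension~$d$.

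\begin{lem}\label{lem:growth}
Let $b\in\R$, and let $\mathcal K_b$ be the space of functions $r$ on $\Omega$ with growth exponent at most $b$ and $Lr=O(|x|^{b-3})$. The functions with growth exponent less than $b$ form a subspace of $\mathcal K_b$ of codimension at most $\dim\cH_b$. Consequently, the functions $w_\phi$, for $\phi$ in a basis of $\cH_b$, span a complement of it.
\end{lem}

We also need a barrier. For a large constant $c$, let $\psi=\min_i(x_i+c)^\sigma$. Taylor's formula, applied to a coordinate achieving the minimum, gives $L\psi\geq c'\ux^{\sigma-2}$ with $c'>0$. Therefore
\begin{equation}\label{eq:green}
g=O(|x|^{-2})\quad\Longrightarrow\quad r=\sum_{n\geq0}P^ng\ \text{ satisfies }\ Lr=g\ \text{ and }\ r=O(\ux^\sigma).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:exact}]
By Proposition~\ref{prop:formal}, we may assume that $f$ decays rapidly on $\Omega$. Solve $Lr=f$ by \eqref{eq:green}. The growth exponent $b$ of $r$ is at most $\sigma<\min\Pi$. If it is finite, Lemma~\ref{lem:growth} shows that $-b\in\Pi^*$, and that subtracting a combination of the $w_\phi$, $\phi\in\cH_b$, lowers it. These $w_\phi$ have type $E$ and level $\sigma-b\geq a$.

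Repeat this step. Since $\Pi^*$ is discrete, the growth exponent tends to $-\infty$. Let $w$ be an asymptotic sum of the subtracted functions. Then $r-w$ decays rapidly on $\Omega$. Placing a small bump function at each point of $\Omega$ extends it to an admissible function with no terms. The sum of this extension and $w$ is the required $u$.
\end{proof}

\subsection{Series expansion at the critical point}
Take
\[
E_\emptyset=\Pi^*+\mathcal G,\qquad E_I=E_\emptyset+\Pi_I\quad(\emptyset\ne I\subsetneq[d]).
\]
This family is closed for $\kappa=0$. Regard $\delta_B$ as a bump function. Proposition~\ref{prop:exact} gives admissible functions $U_j$, of type $E-2j$, with $LU_0=\delta_B$ and $LU_j=-U_{j-1}$ on $\Omega$.

Now let $\kappa=1$, fix an integer $M\geq1$, and put $u_0=\chi_{[d]}\sum_{j<M}R^{-2j}U_j$. At the face $[d]$, the source $\chi_{[d]}\delta_B-\cL u_0$ has exponents $0,2,\dots,2M$, and all its terms but the last vanish on $\Omega$. Subtract $\chi_{[d]}$ times those terms. What remains has type $E$, where we set
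\[
E_{[d]}=(E_\emptyset+\Pi)\cup(2M+\N).
\]
The enlarged family is closed. Proposition~\ref{prop:formal} gives $u_1$ of type $E$ such that $(L+\epsilon)(u_0+u_1)-\delta_B=O(\epsilon^{M+1})$ in $\ell^2(\Omega)$, where $\epsilon=R^{-2}$. By \eqref{eq:res},
\[
G(\epsilon)=(u_0+u_1)(A,R)+O(\epsilon^M).
\]
Expand the right-hand side at the face $[d]$. Since $M$ is arbitrary, we obtain, as $\epsilon\downarrow0$,
\begin{equation}\label{eq:G}
G(\epsilon)\sim\sum_{j\geq0}U_j(A)\epsilon^j+\sum_{\beta\in\Pi+\Pi^*+\mathcal G}\epsilon^{\beta/2}Q_\beta(\log\epsilon),
\end{equation}
with polynomials $Q_\beta$. The expansion in Theorem~\ref{thm:orthant} follows from \eqref{eq:G} and the next lemma.

\begin{lem}\label{lem:transfer}
The expansion \eqref{eq:G} transfers term by term to $q(A,B;n)$. A monomial $\epsilon^\beta(\log\epsilon)^m$ contributes terms $n^{-\beta-1-j}(\log n)^{m'}$ with $j\in\N$, where $m'\leq m$ if $\beta\notin\N$, and $m'\leq m-1$ if $\beta\in\N$. The term with $j=0$ and the largest allowed $m'$ has a non-zero coefficient.
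\end{lem}

\begin{proof}
The operator $P$ is a compression of a convolution operator on $\ell^2(B+\Lambda)$. So its numerical range lies in the convex hull $W$ of the values of $S$ on the unit torus, and $|G(\epsilon)|\leq1/\operatorname{dist}(1+\epsilon,W)$. The set $W$ lies in the closed unit disc. It meets the unit circle only at the roots of unity of order dividing the period. Also $|\Im S|\leq C(1-\Re S)$ on the torus, because the walk is centred and non-degenerate. Hence $G$ is holomorphic and $O(1/|\epsilon|)$ in a sector $|\arg\epsilon|\leq\Theta$ with $\Theta>\pi/2$.

A remainder in \eqref{eq:G} that is $O(\epsilon^M)$ on the positive axis is then $O(|\epsilon|^{M(1-|\arg\epsilon|/\Theta)-1})$ in the sector, by the Phragm\'en--Lindel\"of principle. As $M$ is arbitrary, \eqref{eq:G} holds in every smaller sector. The other dominant singularities of $\sum q(A,B;n)t^n$ are rotations of the one at $t=1$, and they contribute equally along the residue class of $n$. Singularity analysis \cite[Ch.~VI]{FS} gives the result.
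\end{proof}

\section{Quadrant models with arbitrary steps}\label{sec:plane}

\noindent Let $d=2$. We now write $z=(z_1,z_2)$ for lattice points and $x=e^\xi$, $y=e^\eta$ for the variables of $S$. We may assume that each coordinate projection of $\Lambda$ is $\Z$: if it is $g\Z$, replace $z_j$ by $\lceil z_j/g\rceil$.

Let $\pp\geq2$ be the numerator of $\rho$, with $\pp=\infty$ if $\rho$ is irrational. Let $\cM$ consist of the monomials
\[
\epsilon^{k\rho+\ell}(\log\epsilon)^m\quad(k\geq1,\ m\leq\ell)\qquad\text{and}\qquad\epsilon^\ell(\log\epsilon)^m\quad(m\leq(\ell-\pp+1)_+),
\]
with $k,\ell,m\in\N$. This set is stable under products, and its elements other than $1$ have exponent at least $1$. By Lemma~\ref{lem:transfer}, the expansion in Theorem~\ref{thm:plane} follows if $G$ has an expansion in $\cM$. (For rational $\rho$, lowering $k$ by the denominator only increases $\ell$.)

\subsection{Local parametrisation of the zero-set of the kernel}
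By the Morse lemma, there are holomorphic coordinates $u,v$ near $(x,y)=(1,1)$, complex conjugate at real points, such that $S=1+uv$ and, to first order,
\[
\xi=-c_1(u+v),\qquad\eta=-c_2(e^{-i\theta}u+e^{i\theta}v),\qquad c_1,c_2>0.
\]
We work on the universal cover of the curve $uv=\epsilon$, with $\log u+\log v=\log\epsilon$.

Let $\iota_1$ and $\iota_2$ be the local holomorphic involutions that preserve $S$ and fix $x$, respectively $y$. They preserve $uv$ and exchange the two axes. They therefore act by
\begin{equation}\label{eq:iota}
(\log u,\log v)\mapsto(\log v+f_j,\ \log u-f_j),
\end{equation}
with $f_j$ holomorphic, $f_1(0)=0$ and $f_2(0)=2i\theta$.

Fix a small $\delta>0$. Let $\gamma$ be the path
\[
u=t_1e^{i\theta/2},\qquad v=t_2e^{-i\theta/2},\qquad t_1t_2=\epsilon,\qquad 0<t_1,t_2\leq\delta,
\]
oriented by increasing $t_1$. Since $\theta<\pi$, we have
\begin{equation}\label{eq:decay}
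|x|,|y|\leq e^{-c(t_1+t_2)}\qquad\text{for }(t_1,t_2)\in[0,\delta]^2.
\end{equation}

Large steps create boundary layers. Let $J$ be the largest downward jump. By Rouch\'e's theorem, the polynomial $y^J(1+\epsilon-S(1,y))$ has $J$ roots in the unit disc for $\epsilon>0$. At $\epsilon=0$, its only root on the unit circle is the double root $1$, and $J-1$ roots remain inside. Let $W(y)$ be the corresponding monic factor of $y^J(1+\epsilon-S(x,y))$. It is holomorphic in $(x,\epsilon)$ near $(1,0)$. For $j\geq1-J$, put
\[
r_j=y^{1-J}\cdot(y^{j+J-1}\bmod W),\qquad N_1=y^{1-J}W(y).
\]
Then $r_j$ decays exponentially in $j$. The difference $y^j-r_j$ is zero for $j<0$, and equals $N_1$ for $j=0$. Define $r'_j$ and $N_2$ by exchanging the coordinates, and let
\[
e_z=x^{z_1}y^{z_2}-x^{z_1}r_{z_2}-y^{z_2}r'_{z_1}.
\]
With $\epsilon=uv$, all these are holomorphic functions of $(u,v)$, and $N_1,N_2$ do not vanish at $0$. Since $W$ divides $y^J(1+\epsilon-S)$,
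\begin{equation}\label{eq:free}
\sum_sp_se_{z+s}=(1+\epsilon)e_z\qquad(z_1,z_2\geq1).
\end{equation}

\subsection{Explicit approximate solutions}
We integrate $e_z$ along $\gamma$ against an amplitude chosen to make the boundary values small. Define involutions $T_1,T_2$ by
\[
(T_j\Psi)\frac{du}u=N_j^{-1}\iota_j^*\Bigl(N_j\Psi\frac{du}u\Bigr).
\]
Thus $T_j\Psi$ is $-\Psi\circ\iota_j$ times a holomorphic function equal to $1$ at the origin.

Fix $\nu=k\rho$. For $a,b\in\N$, let $\tau(a,b)=\min(a,b)+\lfloor|a-b|/\pp\rfloor$. This is non-decreasing in $a$ and in $b$. Call $(a,b)$ \emph{resonant} if $e^{2i\theta(a-b)}=1$, that is, if $a=b$ or $\pp$ divides $a-b$. At a resonant pair, lowering $a$ or $b$ strictly lowers $\tau$.

A monomial $u^{\nu+a}v^bQ(\log u,\log v)$ is \emph{good} if the polynomial $Q(X,Y)$ satisfies
\[
\deg_XQ\leq a,\qquad\deg_YQ\leq(b-\pp+1)_+,\qquad\deg Q\leq\tau(a,b).
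\]
A \emph{good series} is a convergent sum, of bounded degree in the logarithms, of good monomials and their images under $u\leftrightarrow v$. Good series are stable under multiplication by holomorphic functions and, by \eqref{eq:iota}, under $T_1$ and $T_2$.

\begin{lem}\label{lem:amp}
For every $M$ there is a good series $\Psi=u^\nu-v^\nu+(\text{terms with }a+b\geq1)$ such that $T_1\Psi=\Psi$, and $T_2\Psi-\Psi$ has only terms with $a+b\geq M$. For every holomorphic $f$, the integral $\int_\gamma f\Psi\,du/u$ has an expansion in $\cM$.
\end{lem}

\begin{proof}
Let $T=T_1T_2$. Since $e^{2i\theta\nu}=1$, the operator $T-1$ sends $u^{\nu+a}v^bQ$ to
\[
u^{\nu+a}v^b\bigl(e^{2i\theta(a-b)}Q(X+2i\theta,Y-2i\theta)-Q(X,Y)\bigr),
\]
plus monomials with larger $(a,b)$ and no larger degrees in $X,Y$. Starting from $u^\nu$, we solve $(T-1)\Psi_0=0$ by induction on $a+b$.

At a non-resonant pair, the displayed map on $Q$ is invertible and preserves degrees. At a resonant pair, it is $\partial_X-\partial_Y$ composed with such a map. It then has a right inverse that raises the total degree by $1$ without raising $\deg_Y$, and another that does not raise $\deg_X$. The right-hand side has total degree less than $\tau(a,b)$. If $a\geq b$, use the first inverse and $\tau(a,b)\leq a$. If $b>a$, use the second and $\tau(a,b)\leq b-\pp+1$. In all cases the new monomial is good.

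Stop when $F=(T-1)\Psi_0$ has only terms with $a+b\geq M$, and put $\Psi=\Psi_0+T_1\Psi_0$. Then $T_1\Psi=\Psi$ and $T_2\Psi-\Psi=T_1F-T_2T_1F$. This proves the first claim.

Now integrate $f\Psi$ term by term. If $\nu+a\ne b$, a good monomial has a primitive of the same form and degrees. The two ends of $\gamma$ give $\epsilon^b$ and $\epsilon^{\nu+a}$, times polynomials in $\log\epsilon$ of degrees at most $\deg_YQ$ and $\deg_XQ$ respectively. These terms lie in $\cM$.

If $\nu+a=b$, then $\nu=j\pp$ for an integer $j$. The integral is $\epsilon^b$ times a polynomial in $\log\epsilon$ of degree at most $a+j+1$. This is at most $b-\pp+1$ when $j\geq2$. For $j=1$, we must show that $(\log\epsilon)^{a+2}$ does not appear. Let $Q_0$ be the part of total degree $a+1$ in the coefficient of $u^bv^b$ in $\Psi$. The coefficients of the proper divisors of $u^bv^b$ have degree at most $a$. So the corresponding part is $f(0)Q_0$ in $f\Psi$, and $-Q_0(Y,X)$ in $T_1\Psi$. Hence $Q_0$ is antisymmetric. The coefficient of $(\log\epsilon)^{a+2}$ is a multiple of $\int_0^1Q_0(t,1-t)\,dt=0$.
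\end{proof}

Write $\|f\|_H=\sup_{z\in\Omega}|z|^H|f(z)|$. Fix an integer $N\geq2$, take $M=12N$ in Lemma~\ref{lem:amp}, and define
\begin{equation}\label{eq:K}
K_k(z;\epsilon)=\int_\gamma e_z\Psi\,\frac{du}u,\qquad g_k=(L+\epsilon)(K_k|_\Omega).
\end{equation}
By \eqref{eq:decay}, $K_k\in\ell^2(\Omega)$. By Lemma~\ref{lem:amp}, each value $K_k(z;\epsilon)$ has an expansion in $\cM$. Let $K_k(z;0)$ be its constant term.

\begin{lem}\label{lem:K}
The function $g_k$ has an expansion in $\cM$ up to $O(\epsilon^N)$ in the norm $\|\cdot\|_{9N}$. The growth exponent of $K_k(\cdot\,;0)$ is $-k\rho$.
\end{lem}

\begin{proof}
By \eqref{eq:free}, $g_k(z)=\sum_{s:\,z+s\notin O}p_sK_k(z+s)$. So we must bound the coefficients and the remainder of the expansion of $K_k$ on the boundary rows and columns.

We use the following estimate. If $h$ is smooth on $[0,\delta]^2$, the integral of
\[
h(t_1,t_2)\,t_1^\nu(\log t_1)^m(\log t_2)^{m'}\,dt_1/t_1
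\]
along $\gamma$ has an expansion up to $O(\epsilon^N)$, whose coefficients and remainder are bounded by a multiple of $\|h\|_{C^{2N+2}}$. To see this, use Taylor's formula in both variables. It writes $h$ as the sum of a polynomial, of terms $t_2^bt_1^{N+1}h_b(t_1)$ with $b\leq N$ and their mirror images, and of a remainder $O((t_1t_2)^{N+1})$. The polynomial is integrated explicitly. Each middle term either is $O(\epsilon^N)$, or can be integrated from $0$ instead of $\epsilon/\delta$ with an error $O(\epsilon^N)$.

Consider the rows $z_2\leq0$. By this estimate, the part of $K_k$ containing $r'_{z_1}$ is exponentially small in $z_1$. The rest vanishes unless $z_2=0$. It then equals $\int_\gamma x^{z_1}\beta$, where $\beta=N_1\Psi\,du/u$. We have
\begin{equation}\label{eq:arcs}
2\int_\gamma x^{z_1}\beta=\int_\gamma x^{z_1}(\beta-\iota_1^*\beta)+\int_{\gamma+\iota_1\gamma}x^{z_1}\beta.
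\end{equation}
The path $\iota_1\gamma$ runs in the direction opposite to $\gamma$. By Cauchy's theorem, the last integral reduces to two arcs joining their ends, one near $|u|=\delta$ and one near $|v|=\delta$. These arcs depend holomorphically on $\epsilon$, and $|x|\leq e^{-c\delta}$ on them. Their contribution is exponentially small in $z_1$.

The first integral on the right is zero. Its analogue for the columns is a finite sum of integrals as above, with $h=y^{z_2}h_0$ and $h_0$ vanishing to order $M$ at the origin. By \eqref{eq:decay}, $\|h\|_{C^{2N+2}}=O(z_2^{2N+2-M})=O(z_2^{-9N})$. This proves the first claim.

At $\epsilon=0$, the path $\gamma$ splits into two segments, on which $|e_z|\leq Ce^{-c|z|(t_1+t_2)}$. Hence $K_k(z;0)=O(|z|^{-\nu})$. In every interior direction, Watson's lemma gives
\[
K_k(z;0)=\Gamma(\nu)\Bigl((c_1z_1+c_2e^{-i\theta}z_2)^{-\nu}-(c_1z_1+c_2e^{i\theta}z_2)^{-\nu}\Bigr)+o(|z|^{-\nu}),
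\]
and the main term is not identically zero.
\end{proof}

\subsection{Series expansion at the critical point}\label{sec:iter}
Let $\|f\|_H<\infty$, with $2\leq H\leq9N$. Solve $Lr=f$ by \eqref{eq:green}. As long as the growth exponent $b$ of $r$ is at least $3-H$, Lemma~\ref{lem:growth} applies. It shows that $b=-k\rho$ for some $k$. Since $\dim\cH_b=1$, subtracting a multiple of $K_k(\cdot\,;0)$ lowers the growth exponent. After finitely many steps, we obtain
\[
f=\sum_ka_kg_k(\cdot\,;0)+LV_0,\qquad\|V_0\|_{H-3}<\infty.
\]
Therefore $f-(L+\epsilon)(\sum a_kK_k+V_0)$ has an expansion in $\cM\setminus\{1\}$, up to $O(\epsilon^N)$ in the norm $\|\cdot\|_{H-3}$.

Start with $f=\delta_B$ and $H=9N$. Apply this procedure, then apply it to each coefficient of the error, and so on. After $N$ rounds,
\begin{equation}\label{eq:approx}
\delta_B=\sum_ka_k(\epsilon)g_k+(L+\epsilon)V+O(\epsilon^{N-1})\quad\text{in the norm }\|\cdot\|_{6N}.
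\end{equation}
The sum is finite. The $a_k$ and $V$ are finite combinations of products of $\epsilon$ and of monomials occurring in the $g_k$, and the coefficients of $V$ have finite norm $\|\cdot\|_{6N}$. By \eqref{eq:res},
\begin{equation}\label{eq:G2}
G(\epsilon)=\sum_ka_k(\epsilon)K_k(A;\epsilon)+V(A;\epsilon)+O(\epsilon^{N-2}).
\end{equation}
As $N$ is arbitrary, $G$ has an expansion in $\cM$. This proves the expansion in Theorem~\ref{thm:plane}.

\section{Small steps: logarithms and the group}\label{sec:small}

\subsection{An exact parametrisation}
For small steps, $e_z=x^{z_1}y^{z_2}$ and $N_1=N_2=1$, and $\iota_1,\iota_2$ generate the group of the walk. Both involutions change the sign of the form
\[
\varpi=d\xi/\partial_\eta S=-d\eta/\partial_\xi S
\]
on the curves $S=1+\epsilon$.

We have $\varpi=j(u,v)\,du/u$, where $j$ is a Jacobian and $j(0)\neq0$. Let $j_0(uv)$ be the diagonal part of the series $j$. Integrating term by term, write $j=j_0\cdot(1+(u\partial_u-v\partial_v)f)$, where $f$ has no diagonal part. Replace $(u,v)$ by $(ue^f,ve^{-f})$. Then $\varpi=j_0(\epsilon)\,du/u$. So the functions $f_j$ in \eqref{eq:iota} now depend only on $\epsilon=uv$. A second substitution of the same form, with $f=-f_1/2$, gives
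\[
\iota_1(u,v)=(v,u),\qquad\iota_2(u,v)=(e^{2i\theta(\epsilon)}v,\ e^{-2i\theta(\epsilon)}u).
\]
In both substitutions $f$ is imaginary at real points, so $u$ and $v$ remain conjugate there. The function $\theta(\epsilon)$ is real-analytic, with $\theta(0)=\theta$.

\begin{lem}\label{lem:group}
The group is finite if and only if $\theta(\epsilon)$ is constant.
\end{lem}

\begin{proof}
The map $\iota_2\iota_1$ multiplies $u$ by $e^{2i\theta(\epsilon)}$. So the group is finite if and only if $\theta(\epsilon)/\pi$ is a rational constant. It remains to exclude an irrational constant. This is a classical monodromy argument, a special case of Manin's theorem of the kernel.

For all complex $\epsilon$ outside a finite set, the curve $S=1+\epsilon$ is elliptic \cite{FIM,DER}, with holomorphic differential $\varpi$. On it, $\iota_2\iota_1$ is a translation. For small $\epsilon$, the number $\lambda=2\pi ij_0(\epsilon)$ is a period, and the translation is by $(\theta/\pi)\lambda$. If continuation along a loop changes $\lambda$ into $\lambda'$, then both $\lambda'-\lambda$ and $(\theta/\pi)(\lambda'-\lambda)$ are periods. If $\theta/\pi$ is irrational, this forces $\lambda'=\lambda$.

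Write the period lattice as $\lambda_0(\Z+\tau\Z)$, where $\lambda$ is a positive integer multiple of $\lambda_0$ and $\Im\tau>0$. Then $e^{2\pi i\tau}$ is single-valued, bounded and holomorphic, hence constant. So the area $|\lambda_0|^2\Im\tau$ of the curve stays bounded as $\epsilon\to0$. But the curve contains the annulus $\{|u|,|v|<\delta\}$, whose area is of order $\log(1/\epsilon)$. This is a contradiction.
\end{proof}

Put $\rho(\epsilon)=\pi/\theta(\epsilon)$, $\rho_1=\rho(\epsilon)-\rho$ and $Z=\epsilon^{\rho(\epsilon)}$. The amplitude
\[
\Psi=u^\nu-v^\nu,\qquad\nu=k\rho(\epsilon),
\]
is exactly invariant under $T_1$ and $T_2$. We use it in \eqref{eq:K}. Only the arcs remain in \eqref{eq:arcs}, so $g_k=g_k'(\epsilon)+Z^kg_k''(\epsilon)$, where $g'_k$ and $g''_k$ are holomorphic at $\epsilon=0$ and uniformly exponentially decaying in $z$. The growth exponent of $K_k(\cdot\,;0)$ is still $-k\rho$. Hence \eqref{eq:approx} and \eqref{eq:G2} hold with $a_k$ and $V$ polynomial in $\epsilon$ and $Z$.

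Let $u_0=\delta e^{i\theta/2}$ and $v_0=\delta e^{-i\theta/2}$. Then
\[
\int_\gamma u^{\nu+a}v^b\frac{du}u=\frac{\epsilon^bu_0^{\nu+a-b}-Z^k\epsilon^av_0^{b-a-\nu}}{\nu+a-b}.
\]
The denominator vanishes at $\epsilon=0$ only if $b-a=k\rho$. Summing over the Taylor series of $e_A$, we get
\begin{equation}\label{eq:Ksmall}
K_k(A;\epsilon)=F_k(\epsilon,Z)+h_k(\epsilon)\,\frac{Z^k-\epsilon^{k\rho}}{k\rho_1}.
\end{equation}
Here $F_k$ and $h_k$ are holomorphic at the origin, and $h_k=0$ unless $k\rho\in\Z$. If $\rho_1\equiv0$, the fraction is to be read as $\epsilon^{k\rho}\log\epsilon$.

\subsection{Infinite groups}
By Lemma~\ref{lem:group}, $\rho_1\not\equiv0$. By \eqref{eq:G2} and \eqref{eq:Ksmall}, for every $N$ there is a polynomial $P_N$ such that
\[
\rho_1G=P_N(\epsilon,Z)+O(\epsilon^{N-2}).
\]
We compute with formal expansions in powers of $\epsilon$ and $\log\epsilon$. Let $\partial$ be the derivation with respect to the symbol $\log\epsilon$, the powers of $\epsilon$ being held constant. Since $Z=\epsilon^\rho\exp(\rho_1\log\epsilon)$, we have $\partial Z=\rho_1Z$.

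Suppose that the powers of $\log\epsilon$ in $G$ are bounded, say $\partial^{m_0}G=0$ with $m_0\geq1$. Then $\rho_1^m(Z\partial_Z)^mP_N$ has valuation at least $N-2$ for all $m\geq m_0$. Given $N'$, choose a polynomial $Q(X)$ divisible by $X^{m_0}$, with $Q(1)=\dots=Q(N')=1$. For large $N$, the valuation of $Q(Z\partial_Z)P_N$ is at least $N'$. Hence so is that of $P_N(\epsilon,Z)-P_N(\epsilon,0)$. As $N'$ is arbitrary, the expansion of $\rho_1G$, and so that of $G$, contains only integer powers of $\epsilon$ and no logarithm. By Lemma~\ref{lem:transfer}, the expansion of $q(A,B;n)$ is then identically zero.

So if this expansion is not zero, the powers of $\log\epsilon$ in $G$ are unbounded. Given $m$, take the least exponent $\beta$ at which a power greater than $m$ occurs. By Lemma~\ref{lem:transfer}, its top term contributes $n^{-\beta-1}(\log n)^{m'}$ with $m'\geq m$. The exponents $\beta-1,\beta-2,\dots$ contribute only lower powers of $\log n$, so there is no cancellation. This proves Theorem~\ref{thm:logs}(2).

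\subsection{Finite groups}
Now $Z=\epsilon^\rho$. By \eqref{eq:G2} and \eqref{eq:Ksmall}, the logarithmic part of $G$ is
\begin{equation}\label{eq:logpart}
\log\epsilon\sum_{k\rho\in\Z,\ k\rho\leq N}a_k(\epsilon)h_k(\epsilon)\epsilon^{k\rho},
\end{equation}
up to $O(\epsilon^{N-2})$. We must show that these $a_k$ contain no fractional power of $\epsilon$. For $k\rho\in\Z$, define
\[
I_k(z;\epsilon)=\oint_{|u|=\sqrt\epsilon}x^{-z_1}y^{-z_2}\bigl(u^{-k\rho}-v^{-k\rho}\bigr)\frac{du}u.
\]
The amplitude is odd under $\iota_1$ and $\iota_2$, so $I_k$ vanishes on both axes. Hence $(L^*+\epsilon)I_k=0$. Expanding in $u$ and $v$ shows that $I_k$ is holomorphic at $\epsilon=0$, and that its coefficient of $\epsilon^\ell$ is a polynomial in $z$ of degree at most $k\rho+2\ell$. For $|\epsilon|\leq\epsilon_0$ it is $O(e^{C\sqrt{\epsilon_0}|z|})$.

\begin{lem}\label{lem:orth}
There is a constant $C\ne0$ such that $\sum_\Omega I_kg_{k'}=C\delta_{kk'}/j_0(\epsilon)$ for all $k'\geq1$ and small $\epsilon>0$.
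\end{lem}

\begin{proof}
Fix $\epsilon$, and let $\psi(z)=\chi(|z|/\lambda)$. Summation by parts gives
\begin{equation}\label{eq:flux}
\sum_\Omega I_kg_{k'}=\lim_{\lambda\to\infty}\sum_{z\in\Omega}K_{k'}(z)\sum_sp_s\bigl(\psi(z)-\psi(z-s)\bigr)I_k(z-s).
\end{equation}
The points $u=\sqrt\epsilon e^{i\varphi}$ describe a strictly convex real curve $\zeta(\varphi)=(\xi,\eta)$. Let $\mathbf n(\varphi)=-\nabla_\zeta S$ be its inner normal. As $\varphi$ runs over $[0,\theta]$, this vector sweeps the directions of the quadrant. Write $z=t\,\mathbf n(\varphi)$ and $H=z\cdot\zeta''(\varphi)>0$. From $\varpi=j_0\,du/u$ we get $\zeta'=ij_0\cdot(\partial_\eta S,-\partial_\xi S)$. Therefore
\[
H=t\,|j_0\det(\mathbf n,\mathbf n')|\qquad\text{and}\qquad dz/H=dt\,d\varphi/|j_0|.
\]

On the real curve, $z\cdot\zeta$ is minimal at $\varphi$. On the ray $u=\sqrt\epsilon e^{w+i\varphi}$, it has a critical point at $w=0$. Its second derivative in $w$ is $-c|z|(|u|+|v|)(1+O(\delta))$ with $c>0$, so its real part is concave. We move $\gamma$ to this ray; the connecting arcs contribute $O(e^{-c'\delta|z|})$, which is negligible. Laplace's method gives, uniformly in $\varphi\in[0,\theta]$,
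\begin{align*}
K_{k'}(z)&=e^{z\cdot\zeta(\varphi)}H^{-1/2}\bigl(C_1\epsilon^{k'\rho/2}\sin(k'\rho\varphi)+o(1)\bigr),\\
I_k(z-s)&=e^{-(z-s)\cdot\zeta(\varphi)}H^{-1/2}\bigl(C_2\epsilon^{-k\rho/2}\sin(k\rho\varphi)+o(1)\bigr),
\end{align*}
with absolute constants $C_1,C_2\ne0$. Moreover,
\[
\sum_sp_se^{s\cdot\zeta}\,s\cdot\nabla\psi=-\mathbf n\cdot\nabla\psi=-\partial_t\psi.
\]
So \eqref{eq:flux} is a limit of Riemann sums. It equals a non-zero constant times
\[
\frac{\epsilon^{(k'-k)\rho/2}}{j_0(\epsilon)}\int_0^\theta\sin(k\rho\varphi)\sin(k'\rho\varphi)\,d\varphi.
\]
Since $\rho\theta=\pi$, the integral is $\delta_{kk'}\theta/2$.
\end{proof}

Let $k\rho\leq N$ be an integer. Pair \eqref{eq:approx} with the Taylor polynomial of $I_k$ of degree $N-1$ in $\epsilon$. This polynomial is $O(|z|^{3N})$, and its image under $L^*+\epsilon$ is $O(\epsilon^N|z|^{3N})$. Lemma~\ref{lem:orth} gives
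\[
a_k(\epsilon)=C^{-1}j_0(\epsilon)I_k(B;\epsilon)+O(\epsilon^{N-1}).
\]
So \eqref{eq:logpart} contains only monomials $\epsilon^\ell\log\epsilon$ with $\ell\in\N$, up to the error term. By Lemma~\ref{lem:transfer}, these produce no $\log n$. This proves Theorem~\ref{thm:logs}(1).

\section{Polyharmonicity of coefficients}\label{sec:poly}

\noindent We have $q(A,B;n+1)=\sum_sp_sq(A+s,B;n)$, and the residue classes on the two sides match. The difference
\[
\frac{(\log(n+1))^m}{(n+1)^\alpha}-\frac{(\log n)^m}{n^\alpha}
\]
expands in the functions $n^{-\alpha-j}(\log n)^{m'}$ with $j\geq1$ and $m'\leq m$. By uniqueness of asymptotic expansions, $\triangle v_{\alpha,m}$ is a linear combination, with constant coefficients, of the $v_{\alpha-j,m'}$ with $j\geq1$ and $m'\geq m$. This combination is finite at each point.

Induction on $\lfloor\alpha-\min\mathcal E\rfloor$ gives the order stated in Theorem~\ref{thm:orthant}. In Theorem~\ref{thm:plane}, the exponent determines $(k,\ell)$. So $\triangle v_{k,\ell,m}$ involves only functions $v_{k,\ell',m'}$ with $0\leq\ell'-m'<\ell-m$, and we conclude by induction on $\ell-m$. Decomposing walks according to their last step gives the same results in the variable $B$.

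\appendix
\section{Proof of Proposition~\ref{prop:cont} and Lemma~\ref{lem:growth}}\label{app}

\begin{proof}[Proof of Proposition~\ref{prop:cont}]
Fix $\tau=2/3\in(1/2,\sigma)$. \emph{Solutions} are locally in $H^1$ and vanish on $\partial O$. By Hardy's inequality, a function that is $O(\ux^{\tau-2})$ is locally in $H^{-1}$. Write $v\in\cA^\tau$ if $x^\beta\partial^\beta v=O(\ux^\tau)$ for all $\beta$. For $\kappa=1$ these bounds include rapid decay at infinity. For $\kappa=0$ they are required on each annulus $1/c\leq|x|\leq c$.

Let $\Sigma=O\cap\{|x|=1\}$, and consider the resolvent
\[
\mathcal R(\zeta)=\bigl(-\Delta_\Sigma-\zeta(\zeta+d-2)\bigr)^{-1}:H^{-1}(\Sigma)\to H^1_0(\Sigma).
\]
By the spectral theorem it is meromorphic, with simple poles at $\Pi\cup(-\Pi^*)$, and it grows polynomially in vertical strips. (For $d=1$, $\Sigma$ is a point and $\Delta_\Sigma=0$.)

\smallskip\noindent\emph{Step 1: existence.}
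If $\kappa=1$, write $F=\sum_jR^{-\alpha-2}(\log R)^jf_j(x/R)$. It suffices to solve $(1-\Delta)u=f$ for each $f=f_j\in\cA^{\tau-2}$. The Lax--Milgram theorem gives a solution. Test the equation against $(K+\min(|x|,T))^{2N}u$ with $K$ large, and let $T\to\infty$. This shows that $|x|^Nu\in L^2$ for all $N$.

If $\kappa=0$, write $F=\sum_j|x|^{-\alpha-2}(\log|x|)^jF_j(x/|x|)$ and take
\[
U=\operatorname*{Res}_{\zeta=-\alpha}\ |x|^\zeta\,\mathcal R(\zeta)\sum_j\frac{j!\,F_j}{(\zeta+\alpha)^{j+1}}.
\]
Put $(u,f)=(U,F)$, or $(u,f)=(\phi,0)$ for the last claim of the proposition. In all cases $(\kappa-\Delta)u=f$, and we must find the expansions of $u$.

\smallskip\noindent\emph{Step 2: a local estimate.}
Let $\mathcal B$ be a ball of radius $\ell$, and let $\|\cdot\|_{\mathcal B}$ denote the quadratic mean on $\mathcal B$. If $v$ is a solution with $|(\kappa-\Delta)v|\leq K\ux^{\tau-2}$ in $\mathcal B\cap O$, then
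\begin{equation}\label{eq:local}
\sup_{\frac12\mathcal B}\frac{|v|}{\ux^\tau}+\ell^{1-\tau}\|\nabla v\|_{\frac12\mathcal B}\leq C\bigl(K+\ell^{-\tau}\|v\|_{\mathcal B}\bigr).
\end{equation}
The gradient bound is Caccioppoli's inequality combined with Hardy's. For the other bound, note that $-\Delta\ux^\tau\geq c\ux^{\tau-2}$ in the sense of distributions. So $(|v|-CK\ux^\tau)_+$, extended by zero, is subharmonic in $\mathcal B$. It vanishes on each half-space $\{x_i\leq0\}$. It is therefore at most $C\|v\|_{\mathcal B}\min(1,\ux/\ell)$ on $\frac12\mathcal B$.

\smallskip\noindent\emph{Step 3: $u\in\cA^\tau$.}
Consider a point $x$ with $x_1\leq\dots\leq x_d$. In the ball of centre $x$ and radius $cx_d$, with $c$ small, \eqref{eq:local} gives $u=O(\ux^\tau)$. This ball does not meet $\{x_d=0\}$, so difference quotients of $u$ in the direction $d$ are again solutions. Applying \eqref{eq:local} to them repeatedly, on shrinking balls, gives $x_d^j\partial_d^ju=O(\ux^\tau)$ for all $j$. Repeat the argument for these derivatives, in the direction $d-1$ and in a ball of radius $c'x_{d-1}$, and so on down to $x_1$. This gives $u\in\cA^\tau$.

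\smallskip\noindent\emph{Step 4: expansion at a face $I\neq\emptyset$.}
Let $\xi=x_I$, $z=x_{[d]\setminus I}$, $\ell=\min(1,\min_jz_j)$, $h=|\xi|/\ell$ and $D=\xi\cdot\partial_\xi$. We work in the region $h\leq C$. Let $\mathcal D=((E_I-\alpha)\cup\Pi_I)+\N$. We claim that for every $b\in\frac12\N$ there is a non-zero polynomial $Q$, with roots in $\mathcal D$, such that $Q(D)u\in h^b\cA^\tau$. Step~3 is the case $b=0$.

Assume the claim for $b$. Write the equation as
\begin{equation}\label{eq:split}
-\Delta_Iu=f+A_1u+A_2u,
\end{equation}
where $A_1$ collects the mixed derivatives $\partial_\xi\partial_z$, and $A_2$ collects the derivatives $\partial_z\partial_z$ and $-\kappa$. Both $A_1$ and $A_2$ map $h^b\cA^\tau$ to $h^{b+1}\cA^{\tau-2}$. Choose $Q_f$, with roots in $E_I-\alpha-2$, such that $Q_f(D)f\in h^{b+1}\cA^{\tau-2}$. Set
\[
\tilde Q(X)=Q(X)Q(X-1)Q(X-2)Q_f(X-2),\qquad v=\tilde Q(D)u.
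\]
Then $v\in h^b\cA^\tau$, and
\[
-\Delta_Iv=\tilde Q(D+2)f+A_1\tilde Q(D+1)u+A_2\tilde Q(D+2)u\in h^{b+1}\cA^{\tau-2}.
\]

Freeze $z$, multiply $v$ by $\chi(h)$, and take the Mellin transform $\hat v(\zeta)=\int h^{-\zeta}v\,dh/h$. It is holomorphic for $\Re\zeta<\tau+b$, with values in $H^1_0$ of the spherical simplex of $I$. The transform $\hat g$ of $-|\xi|^2\Delta_Iv$ is holomorphic for $\Re\zeta<\tau+b+1$, with values in $H^{-1}$. Both decay rapidly on vertical lines, and $\hat v=\mathcal R_I(\zeta)\hat g$, where $\mathcal R_I$ is the resolvent for the variables $\xi$.

Let $Q_1$ have as roots the elements of $\Pi_I$ below $\tau+b+1$. Then $Q_1\hat v$ is holomorphic for $0<\Re\zeta<\tau+b+1$. Shifting the line of Mellin inversion shows that the quadratic mean of $Q_1(D)v$ on spheres is $O(|\xi|^\tau h^{b+1/2})$. Now apply Steps 2 and 3 in the variables $\xi$, on dyadic annuli. The same argument applies to each $z^\beta\partial_z^\beta v$, with constants independent of $z$. We obtain $Q_1(D)v\in h^{b+1/2}\cA^\tau$, which proves the claim for $b+1/2$.

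So $u$ is polyhomogeneous in the ratios, with degrees in $\xi$ belonging to $\mathcal D$. A term of $U$ of degree $\beta$ in $\xi$ has exponent $\alpha+\beta$ at $I$. This gives the stated exponents.

\smallskip\noindent\emph{Step 5: finite rank.}
Let $u_\beta$ be the term of degree $\beta$ in $\xi$. By \eqref{eq:split},
\[
-\Delta_Iu_\beta=f_{\beta-2}+A_1u_{\beta-1}+A_2u_{\beta-2}.
\]
By induction on $\beta$, the right-hand side, viewed as a function of $\xi$, stays in a finite-dimensional space as $z$ varies. The log-homogeneous solutions of $\Delta_I\phi=0$ of degree $\beta$ also form a finite-dimensional space. Hence $u_\beta$ has finite rank.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:growth}]
Let $b^*=2-d-b$, so that $\dim\cH_{b^*}=\dim\cH_b$. For $\phi$ in a basis of $\cH_{b^*}$, let $w^*_\phi$ be given by \eqref{eq:w} for the reversed walk. The sums
\[
\sum_\Omega\bigl(w_\phi^*Lr-rL^*w^*_\phi\bigr)
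\]
have terms $O(|x|^{-d-1})$, so they define linear forms on $\mathcal K_b$. Suppose that they all vanish at a function $r$ of growth exponent exactly $b$. It suffices to reach a contradiction.

Choose $\eta\in(0,1)$ so that $[b-\eta,b+\eta]\setminus\{b\}$ avoids $\Pi\cup(-\Pi^*)$. Put $g(x)=|r(x)|\,|x|^{-b}$. Take points $z_n\to\infty$ with $g(z_n)\geq|z_n|^{-\eta/2}$, and let $x_n$ maximise
\[
g(x)\exp\bigl(-\eta\,\bigl|\log(|x|/|z_n|)\bigr|\bigr).
\]
With $\lambda_n=|x_n|$, we have $g(x_n)\lambda_n^\eta\geq|z_n|^{\eta/2}$. So $\lambda_n\to\infty$ and $g(x_n)\geq\lambda_n^{-\eta}$. By the triangle inequality, the rescaled functions $r_n(y)=r(\lambda_ny)/|r(x_n)|$ satisfy
\begin{equation}\label{eq:peak}
|r_n(y)|\leq\max(|y|^{b-\eta},|y|^{b+\eta}).
\end{equation}
Moreover, $\lambda_n^2(Lr)(\lambda_ny)/|r(x_n)|\to0$ uniformly on annuli.

We check that the $r_n$ are asymptotically equicontinuous on annuli. Let $|x|\asymp\lambda$, and let $K$ bound $|r|+\lambda^2|Lr|$ on the ball of centre $x$ and radius $|x|/2$. For large $c$ and $C$, the function
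\[
x'\mapsto\frac{|x'-x|^2}{\lambda^2}+C\Bigl(\frac{x_i'+c}\lambda\Bigr)^\sigma
\]
has image at least $\lambda^{-2}$ under $L$ in this ball. The maximum principle gives $|r(x)|\leq C'K(\ux/\lambda)^\sigma$.

Away from the boundary, run the walk in continuous time for a time $t$. Its displacement is $\sum_ssN_s$, with independent Poisson variables $N_s$ of means $p_st$. Shifting one $N_s$ by $1$ changes its law by $O(t^{-1/2})$ in total variation. By Kolmogorov's inequality, the walk travels a distance $c\ux$ before time $t$ with probability $O(t/\ux^2)$. So, for $x'\in\Omega$ with $|x-x'|$ small compared with $\ux$,
\[
|r(x)-r(x')|\leq CK\Bigl(\frac{|x-x'|}{\sqrt t}+\frac t{\ux^2}\Bigr).
\]
Taking for $t$ a small multiple of $\lambda^2$ gives the equicontinuity.

A subsequence of $r_n$ therefore converges, locally uniformly on $\overline O\setminus\{0\}$, to a continuous function $H$. This function vanishes on the boundary, and it is not zero since $|r_n(x_n/\lambda_n)|=1$. Testing against smooth functions shows that $\Delta H=0$. Expand $H$ in the eigenfunctions of $\Delta_\Sigma$. By \eqref{eq:peak} and the choice of $\eta$, we get $H\in\cH_b$.

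Finally, let $\psi_n=\chi(|x|/\lambda_n)$. Since the linear forms vanish at $r$,
\[
\sum_\Omega r\,[L^*,\psi_n]w^*_\phi=\sum_\Omega\psi_n\bigl(w^*_\phi Lr-rL^*w^*_\phi\bigr)=O(\lambda_n^{-1}).
\]
Divide by $g(x_n)\geq\lambda_n^{-\eta}$ and let $n\to\infty$. By \eqref{eq:level}, \eqref{eq:w} and the homogeneity of $\phi$, we have $\nabla w^*_\phi=O(\ux^{\sigma-1}|x|^{b^*-\sigma})$. This justifies dominated convergence on the left-hand side, and we obtain
\[
\int_OH\,[\Delta,\chi(|y|)]\phi\,dy=0.
\]
By Green's formula, this integral is a non-zero multiple of $(b-b^*)\int_\Sigma H\phi$. We have $b\ne b^*$, because $\cH_b\neq0$. So $H$ is orthogonal on $\Sigma$ to all of $\cH_{b^*}$. But $\cH_b$ and $\cH_{b^*}$ restrict to the same eigenspace of $\Delta_\Sigma$. Hence $H=0$, a contradiction.
\end{proof}

\end{document}
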